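\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Maximal operators and log-concave measures]{On the sharp range of strong type inequalities for the non-centered maximal operator associated with log-concave measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the non-centered Hardy--Littlewood maximal operator associated with an arbitrary log-concave measure on $\R^d$, $d\geq2$, is of strong type $(p,p)$ for every $p>2-2/d$, with a bound depending only on $d$ and $p$. This range is sharp, and the critical exponents of log-concave measures fill exactly the interval $[1,2-2/d]$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a locally finite Borel measure on $\R^d$. The \emph{centered} and \emph{non-centered Hardy--Littlewood maximal operators} associated with $\mu$ are
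\[
M^cf(x)=\sup_{r>0}\frac{1}{\mu(B(x,r))}\int_{B(x,r)}|f|\,d\mu,\qquad
Mf(x)=\sup_{B\ni x}\frac{1}{\mu(B)}\int_B|f|\,d\mu,
\]
where the suprema run over open Euclidean balls of positive measure.

As usual, strong type $(p,p)$ means boundedness on $L^p(\mu)$, and weak type $(p,p)$ means boundedness from $L^p(\mu)$ to $L^{p,\infty}(\mu)$. Both operators are bounded on $L^\infty(\mu)$, so by the Marcinkiewicz theorem weak type $(p_0,p_0)$ implies strong type $(p,p)$ for all $p>p_0$. The Besicovitch covering theorem shows that $M^c$ is always of weak type $(1,1)$. The same is true of $M$ if $d=1$ or if $\mu$ is doubling. In general, the range of admissible exponents for $M$ depends on $\mu$.

On abstract spaces this range is unrestricted. H.-Q. Li \cite{Li1,Li2} obtained prescribed critical exponents on cusp spaces, and Kosz \cite{K} proved that every configuration of weak and strong type inequalities for $M^c$ and $M$ that is allowed by interpolation and by $M^c\le M$ occurs on some metric measure space. Even a radial measure on $\R^d$ can make $M$ unbounded on every $L^p$ with $p<\infty$, see Infante \cite{I}. These examples were made for the purpose, and one would like to know what happens for the non-doubling measures that arise in analysis and probability. The basic such class consists of the \emph{log-concave} measures
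\[
d\mu=e^{-V}dx,
\]
where $V\colon\R^d\to(-\infty,\infty]$ is convex and finite on some non-empty open set.

Several members of this class have been studied. Sj\"ogren \cite{S} showed that weak type $(1,1)$ fails for the Gaussian measure, and Vargas \cite{V} characterized it among rotation invariant measures of full support. Forzani, Scotto, Sj\"ogren and Urbina \cite{FSSU} proved that the Gaussian operator is of strong type $(p,p)$ for all $p>1$. Sj\"ogren and Soria \cite{SS} extended this to a family of radial measures. Nowak, Sasso, Sj\"ogren and Stempak \cite{NSSS} obtained the same range for the density $e^{-|x_1|-\dots-|x_d|}$ when $d\leq4$. Recently Bui and Ly \cite{BuL} settled this density in every dimension, together with its Laguerre-type variants and all $\ell^q$ balls. In each case the answer is $p>1$, and the proof uses the explicit form of the measure. To our knowledge, no inequality with $p<\infty$ was known for the whole class.

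Here we determine the sharp range for log-concave measures. It turns out to depend on the dimension. Following \cite{K}, let $P_s$ and $P_w$ be the sets of $p\in[1,\infty]$ for which $M$ is of strong and of weak type $(p,p)$, respectively. We write $x=(x',x_d)\in\R^{d-1}\times\R$.

\begin{theorem}\label{T1}
Let $d\geq2$.
\begin{enumerate}[label=\rm(\alph*)]
\item For every $p>2-2/d$ there is a constant $C_{d,p}$ such that
\[
\|Mf\|_{L^p(\mu)}\leq C_{d,p}\|f\|_{L^p(\mu)}
\]
for every log-concave measure $\mu$ on $\R^d$ and every $f\in L^p(\mu)$.
\item If $d\geq3$ and $1<p_0\leq2-2/d$, then there is a log-concave measure on $\R^d$ with a continuous positive density for which $P_s=P_w=(p_0,\infty]$. For $p_0=2-2/d$ one can take $d\mu=e^{-|x'|-|x_d|}dx$.
\end{enumerate}
\end{theorem}

Thus the possible values of $\inf P_s$ are exactly the points of $[1,2-2/d]$, the value $1$ being attained by Lebesgue measure. In particular, $M$ is always bounded on $L^2(\mu)$, and in the plane it is bounded on $L^p(\mu)$ for all $p>1$.

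The range improves when $V$ cannot turn abruptly from nearly constant to steep. For $\gamma>0$ we say that a finite convex function $V$ satisfies condition $(C_\gamma)$ if there is $A\geq1$ such that, whenever $k\geq1$ and the oscillation of $V$ on a segment $[y,z]$ is at most $k$, we have
\begin{equation}\label{Cg}
V\Big(z+\frac{z-y}{R}\Big)\leq V(z)+1\qquad\text{for }R=Ae^{k/\gamma}.
\end{equation}
By convexity the inequality then also holds for all larger $R$. Put
\[
p_d(\gamma)=1+\frac{d-2}{d+2\gamma},\qquad\gamma\geq0,
\]
so that $p_d(0)=2-2/d$.

\begin{theorem}\label{T2}
Let $d\geq2$ and $d\mu=e^{-V}dx$, where $V$ satisfies $(C_\gamma)$. Then $M$ is of strong type $(p,p)$ for every $p>p_d(\gamma)$. In particular, if $V$ is a convex polynomial, then $M$ is of strong type $(p,p)$ for every $p>1$.
\end{theorem}

The last assertion contains the theorem of \cite{FSSU}. Our results do not contain those of \cite{NSSS,BuL} for small $p$, and we do not treat balls of non-Euclidean norms.

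Both theorems rest on a Hardy-type inequality for the caps of an arbitrary convex set, proved in Section 2. In Section 3 we pass from caps to balls, and in Section 4 we study the examples. The proofs of Theorems \ref{T1} and \ref{T2} are completed in Section 5.

We use Macbeath regions \cite{Mac}, whose relation to caps goes back to \cite{ELR,BL}. Counting caps by pairing a convex body with its polar is an idea familiar from polytope approximation, see \cite{AAFM}. The unweighted case $\alpha=0$ of Proposition \ref{L2} is a version of Hilbert's inequality for convex sets. Related kernels occur in the theory of Hankel operators on Paley--Wiener spaces \cite{BP}, and we claim no novelty for that case. Finally, our extremal example is modeled on the light cone, where the exponent $2-2/d$ appears in the work of B\'ekoll\'e and Bonami \cite{BB} on the Bergman projection.

\section{Caps of convex sets}

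In this section and the next, $\Omega$ is a non-empty bounded open convex subset of $\R^d$, functions are non-negative, and $|\cdot|$ and $\|\cdot\|_p$ refer to Lebesgue measure. The constants implicit in $\lesssim$ and $\approx$ may depend on $d$ and on the exponents and fixed parameters of the statement. They never depend on $\Omega$ or on the parameter $R$. We write $B_r=B(0,r)$.

We need two standard facts.
\begin{enumerate}[label=(\roman*)]
\item (John's theorem.) For every non-empty bounded open convex set $S$ there are a point $x$ and an open ellipsoid $E$ centered at $0$ such that $x+E\subset S\subset x+dE$. If $S=-S$, one can take $x=0$ and replace $d$ by $\sqrt d$.
\item If $S$ is open and convex and $B$ is a ball of radius $r$, then
\begin{equation}\label{layer}
|\{z\in S\cap B:\dist(z,S^c)\leq\varepsilon\}|\lesssim r^{d-1}\min(\varepsilon,r).
\end{equation}
Indeed, the inner $\varepsilon$-layer of the convex set $S\cap B$ has volume at most $\varepsilon$ times its surface area, and this area is at most that of $B$.
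\end{enumerate}

For $x\in\Omega$ let
\[
K(x)=(\Omega-x)\cap(x-\Omega)
\]
be the Macbeath region of $x$, translated to the origin. If $y=x+u\in\Omega$ and $u\in\theta K(x)$ with $\theta>0$, then
\begin{equation}\label{mac}
K(y)\subset(1+\theta)K(x),\qquad\text{and}\qquad(1-\theta)K(x)\subset K(y)\ \text{ if }\theta<1.
\end{equation}
These inclusions follow from convexity and the identities
\[
x\pm\frac{w}{1+\theta}=\frac{(y\pm w)+\theta(x-u/\theta)}{1+\theta},\qquad
y\pm(1-\theta)w=\theta\Big(x+\frac u\theta\Big)+(1-\theta)(x\pm w).
\]

Let $h(\xi)=\sup_{x\in\Omega}x\cdot\xi$ and $g(x,\xi)=h(\xi)-x\cdot\xi$. For $\xi\in\R^d$ and $x\in\Omega$ put
\[
C(\xi)=\{x\in\Omega:g(x,\xi)<1\},\qquad\Omega^x=\{\xi\in\R^d:g(x,\xi)<1\}.
\]
Thus $C(\xi)$ is a cap of $\Omega$, and $\Omega^x$ is the interior of the polar body of $\Omega-x$. Let $q_x(u)=\inf\{s>0:u\in s(\Omega-x)\}$. This function is sublinear, and $q_x(z-x)<1$ for $z\in\Omega$. For $x\in C(\xi)$ define
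\[
D(x,\xi)=\max\Big\{1,\sup_{z\in C(\xi)}q_x(x-z)\Big\}.
\]
Equivalently, $D(x,\xi)$ is the least $s\geq1$ such that $C(\xi)\subset x+s\overline{K(x)}$. It is large when $x$ is close to $\partial\Omega$ relative to the shape of the cap.

\subsection{} We start with an $L^2$ estimate that gains almost half a power of $D$.

\begin{proposition}\label{L2}
Let $d\geq1$ and $0\leq\alpha<1/2$. Then
\[
\int_{\R^d}\Big(\int_{C(\xi)}f(x)D(x,\xi)^\alpha\,dx\Big)^2d\xi\lesssim\|f\|_2^2.
\]
\end{proposition}

\begin{proof}
We use induction on $d$. We regard $\R^0$ as a point of unit mass with $D=1$, so that the case $d=0$ is trivial.

Write $x=(y,t)$ and $\xi=(\eta,\tau)$ with $t,\tau\in\R$. Let $\Pi$ be the projection of $\Omega$ onto the last axis. For $t\in\Pi$ let $\Omega_t=\{y:(y,t)\in\Omega\}$, and denote by $h_t,g_t,C_t,D_t$ the objects associated with $\Omega_t$.

Fix $\eta$. The function $\psi(t)=-h_t(\eta)$ is convex on $\Pi$, and its Legendre transform is $\psi^*(\tau)=h(\eta,\tau)$. Hence
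\begin{equation}\label{split}
g(x,\xi)=g_t(y,\eta)+G(t,\tau),\qquad G(t,\tau)=\psi(t)+\psi^*(\tau)-t\tau,
\end{equation}
and both summands are non-negative. Consider the non-empty bounded open intervals
\[
J(\tau)=\{t\in\Pi:G(t,\tau)<1\},\qquad I(t)=\{\tau\in\R:G(t,\tau)<1\}.
\]
If $x\in C(\xi)$, then $y\in C_t(\eta)$ and $t\in J(\tau)$ by (\ref{split}). We claim that moreover
\begin{equation}\label{mult}
D(x,\xi)\leq6D_t(y,\eta)\big(1+2|I(t)||J(\tau)|\big).
\end{equation}

Write $I=I(t)$, and let $\tau_0$ be a subgradient of $\psi$ at $t$, so that $G(t,\tau_0)=0$. By convexity, $G(t,\tau')\geq|\tau'-\tau_0|/|I|-1$ for all $\tau'$. Therefore, for $|r|\leq1/|I|$,
\[
\psi^{**}(t+r)=\sup_{\tau'}\big(\psi(t)+r\tau'-G(t,\tau')\big)\leq\psi(t)+r\tau_0+1.
\]
The function $\psi^{**}$ equals $\psi$ on $\Pi$ and is infinite outside $\overline\Pi$. Consequently, for $|r|=1/(2|I|)$ we have $t+r\in\Pi$ and
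\[
G(t+r,\tau)\leq G(t,\tau)+r(\tau_0-\tau)+1<3.
\]

Now let $z\in C(\xi)$ have last coordinate $t'$, so that $t'\in J(\tau)$. Take $r$ as above with $r(t'-t)\leq0$. By (\ref{split}) there is $w\in\Omega$ with last coordinate $t+r$ and $g(w,\xi)<3$. Put
\[
\theta=\frac{|r|}{|r|+|t'-t|},\qquad u=\theta z+(1-\theta)w.
\]
Then $u$ has last coordinate $t$ and $g(u,\xi)<3$. Identifying this slice of $\Omega$ with $\Omega_t$, we get $g_t(u,\eta)<3$. Choose $u_0\in\Omega_t$ with $g_t(u_0,\eta)$ so small that $u_1=(u+2u_0)/3$ belongs to $C_t(\eta)$. Since
\[
x-u=3(x-u_1)+2(u_0-x),\qquad x-z=\theta^{-1}(x-u)+(\theta^{-1}-1)(w-x),
\]
sublinearity gives $q_x(x-u)\leq3D_t(y,\eta)+2$ and then $q_x(x-z)\leq\theta^{-1}(3D_t(y,\eta)+3)$. As $\theta^{-1}\leq1+2|I(t)||J(\tau)|$, this proves (\ref{mult}).

Next we treat the one-dimensional kernel. If $t,t'\in J(\tau)$ and $\tau'\in I(t)$, then
\[
(t'-t)(\tau'-\tau)=G(t,\tau')+G(t',\tau)-G(t,\tau)-G(t',\tau')<2.
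\]
Taking $t'$ on both sides of $t$, we get $|I(t)|\leq4/\dist(t,\partial J(\tau))$. Symmetrically, $|J(\tau)|\leq4/\dist(\tau,\partial I(t))$ for $\tau\in I(t)$. Since $\alpha+1/2<1$, it follows that
\begin{align*}
\int_{J(\tau)}\big(|I(t)||J(\tau)|\big)^\alpha|I(t)|^{1/2}\,dt&\lesssim|J(\tau)|^{1/2},\\
\int_{I(t)}\big(|I(t)||J(\tau)|\big)^\alpha|J(\tau)|^{1/2}\,d\tau&\lesssim|I(t)|^{1/2}.
\end{align*}
We apply Schur's test, both with the given $\alpha$ and with $\alpha=0$. It shows that the kernel $\mathbf 1_{\{G<1\}}(1+2|I(t)||J(\tau)|)^\alpha$ defines a bounded operator from $L^2(dt)$ to $L^2(d\tau)$, uniformly in $\eta$.

Finally, put $F(t,\eta)=\int_{C_t(\eta)}f(y,t)D_t(y,\eta)^\alpha\,dy$. By (\ref{mult}) and the kernel estimate, the integral in the statement is at most a constant times $\int_\Pi\int F(t,\eta)^2\,d\eta\,dt$. The induction hypothesis, applied to each $\Omega_t$, completes the proof.
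\end{proof}

\subsection{} From now on $d\geq2$. The next estimate counts the essentially different caps that contain a given point.

\begin{proposition}\label{L1}
For $x\in\Omega$ and $R\geq1$,
\[
\int_{\{\xi\in\Omega^x:\ D(x,\xi)\leq R\}}|C(\xi)|\,d\xi\lesssim R^{(d-2)/2}\log^2(2R).
\]
\end{proposition}

\begin{proof}
The statement is affine invariant, so we may assume that $x=0$ and $B_1\subset K(0)\subset B_{\sqrt d}$. Then $\Omega^0=\{h<1\}\subset B_1$. For $\xi\in\Omega^0$ let $\rho(\xi)=\sup_{z\in C(\xi)}|z|$. The cap $C(\xi)$ contains half of $B_1$, and hence $1\leq\rho(\xi)\leq\sqrt d\,D(0,\xi)$.

For $s,\rho\in\{1,2,4,\dots\}$ let
\[
A=\{\xi\in\Omega^0:(2s)^{-1}<|\xi|\leq s^{-1},\ \rho\leq\rho(\xi)<2\rho\},\qquad U=\bigcup_{\xi\in A}C(\xi).
\]
If $\xi\in A$ and $z\in C(\xi)$, then $z+\xi/|\xi|^2\notin\Omega$. Thus $U\subset\Omega\cap B_{2\rho}$ lies within distance $2s$ of $\Omega^c$, and (\ref{layer}) gives
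\[
|U|\lesssim\rho^{d-1}\min(s,\rho).
\]
On the other hand, for $\xi\in A$ there is $z\in C(\xi)$ with $|z|>\rho/2$. Since $z\cdot\xi>h(\xi)-1\geq-1$, we have $h(\xi+2z/|z|^2)>1$. So $\xi$ lies within distance $4/\rho$ of the complement of $\Omega^0$, and (\ref{layer}) gives
\[
|A|\lesssim s^{1-d}\min(1/\rho,1/s).
\]

Proposition \ref{L2} with $\alpha=0$ and $f=\mathbf 1_U$ yields $\int_A|C(\xi)|^2d\xi\lesssim|U|$. By the Cauchy--Schwarz inequality,
\[
\int_A|C(\xi)|\,d\xi\lesssim(|A||U|)^{1/2}\lesssim
\begin{cases}(\rho/s)^{(d-2)/2}&\text{if }s\leq\rho,\\(\rho/s)^{d/2}&\text{if }s>\rho.\end{cases}
\]
It remains to sum over all $s$ and over $\rho\leq\sqrt d\,R$.
\end{proof}

We call a pair $(p,\beta)$ \emph{admissible} if
\[
1<p<\infty,\qquad\beta\geq0,\qquad\beta>\frac{d-1}{p}-\frac d2.
\]
The pair $(p,0)$ is admissible precisely when $2-2/d<p<\infty$. If $(p,\beta)$ is admissible, then so is $(p_0,\beta)$ for some $p_0<\min(p,2)$.

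Fix $\lambda\geq1$. For $R\geq1$ and $x\in\Omega$ define
\[
T^R_\Omega f(x)=\frac1{|K(x)|}\int_{\{z\in\Omega:\ z-x\in\lambda K(x),\ K(x)\subset RK(z)\}}f(z)\,dz.
\]

\begin{proposition}\label{Hardy}
If $(p,\beta)$ is admissible and $p\leq2$, then $\|T_\Omega^Rf\|_p\lesssim R^\beta\|f\|_p$.
\end{proposition}

\begin{proof}
Let $d\nu=|C(\xi)|^2d\xi$. For $j\geq0$ put
\[
H_jf(\xi)=\frac1{|C(\xi)|}\int_{\{z\in C(\xi):\ 2^j\leq D(z,\xi)<2^{j+1}\}}f(z)\,dz.
\]
Let $\varepsilon>0$ be small. By Proposition \ref{L1} and Fubini's theorem, the norm of $H_j$ from $L^1(\Omega)$ to $L^1(\nu)$ is $\lesssim2^{j((d-2)/2+\varepsilon)}$. By Proposition \ref{L2}, its norm from $L^2(\Omega)$ to $L^2(\nu)$ is $\lesssim2^{j(-1/2+\varepsilon)}$. Interpolation bounds its norm from $L^p(\Omega)$ to $L^p(\nu)$ by a constant times $2^{j((d-1)/p-d/2+\varepsilon)}$. Therefore $H^R=\sum_{2^j\leq R}H_j$ satisfies
\begin{equation}\label{HR}
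\|H^Rf\|_{L^p(\nu)}\lesssim R^\beta\|f\|_p.
\end{equation}

We claim that for every $x\in\Omega$ there is a set $\Xi(x)$ with $|\Xi(x)|\gtrsim1/|K(x)|$ such that
\begin{equation}\label{Xi}
\Omega\cap(x+\lambda K(x))\subset C(\xi)\subset x+4d(\lambda+2)\overline{K(x)},\qquad\xi\in\Xi(x).
\end{equation}
Assume that $x=0$, and choose $\xi_0+E\subset\Omega^0\subset\xi_0+dE$ by John's theorem. Since $0\in\Omega^0$, we have $\Omega^0\subset2dE$. Hence the polar ellipsoid satisfies $E^\circ\subset2d\,\overline{K(0)}$. Set
\[
\Xi(0)=(\lambda+1)^{-1}(\xi_0+E/2).
\]
Then $|\Xi(0)|\approx1/|E^\circ|\gtrsim1/|K(0)|$. Let $\xi=\xi_1/(\lambda+1)\in\Xi(0)$, and note that $h(\xi_1)<1$.

If $z\in\Omega\cap\lambda K(0)$, then $-z/\lambda\in\Omega$. So $g(z,\xi_1)<1+\lambda$, which means that $z\in C(\xi)$. Conversely, let $z\in C(\xi)$. Then $z\cdot\xi_1>-(\lambda+1)$, while $z\cdot(\xi_1+v/2)<1$ for all $v\in E$. Thus $z\in2(\lambda+2)E^\circ$, and (\ref{Xi}) follows.

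For $\xi\in\Xi(x)$ we have $x\in C(\xi)$ and $|C(\xi)|\approx|K(x)|$. Moreover, every $z$ in the domain of integration of $T_\Omega^Rf(x)$ satisfies $z\in C(\xi)$ and $D(z,\xi)\leq cR$, where $c=4d(\lambda+2)+\lambda$. Hence $T_\Omega^Rf(x)\lesssim H^{cR}f(\xi)$. Averaging over $\Xi(x)$, we get
\[
T_\Omega^Rf(x)^p\lesssim\int_{\{\xi:\ x\in C(\xi)\}}H^{cR}f(\xi)^p\,|C(\xi)|\,d\xi.
\]
Integration in $x$ and (\ref{HR}) finish the proof.
\end{proof}

\section{Balls in convex sets}

We now study averages over the sets $S=\Omega\cap B$, where $B$ is any ball meeting $\Omega$. Its center may lie far outside $\Omega$. We shall see that $S$ has the shape of a truncated Macbeath region
\[
K_\rho(x)=K(x)\cap B_\rho,
\]
and that at each $x$ only $d$ values of $\rho$ need to be considered. For $1\leq j\leq d$ let $a_j(x)$ be the largest radius of an open $(d-j+1)$-dimensional ball centered at $0$ and contained in $K(x)$. These functions are continuous by (\ref{mac}). If $E\subset K(x)\subset\sqrt dE$ and the ellipsoid $E$ has semi-axes $s_1\leq\dots\leq s_d$, then
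\begin{equation}\label{axes}
s_j\leq a_j(x)\leq\sqrt d\,s_j.
\end{equation}

\subsection{} From now on $\lambda=120d^{3/2}$. Fix $R\geq1$ and define
\begin{gather*}
Z_j(x)=\{z\in\Omega:z-x\in\lambda K_{a_j(x)}(x),\ K_{a_j(x)}(x)\subset\lambda RK(z)\},\\
T_jf(x)=\frac1{|K_{a_j(x)}(x)|}\int_{Z_j(x)}f(z)\,dz.
\end{gather*}

\begin{proposition}\label{scales}
If $(p,\beta)$ is admissible, then $\|T_jf\|_p\lesssim R^\beta\|f\|_p$ for $1\leq j\leq d$.
\end{proposition}

\begin{proof}
Write $a=a_j$ and $X_m=\{x\in\Omega:2^m\leq a(x)<2^{m+1}\}$ for $m\in\mathbb Z$. Choose an admissible pair $(p_0,\beta)$ with $p_0<\min(p,2)$. We first show that
\begin{equation}\label{onescale}
\|\mathbf 1_{X_m}T_jf\|_{p_0}\lesssim R^\beta\|f\|_{p_0}\qquad\text{uniformly in }m.
\end{equation}
Partition $\R^d$ into cubes $Q$ of side $\sigma=2^m$, and let $Q^*$ be the concentric open cube of side $(4\lambda+5)\sigma$. Denote by $K'$ the Macbeath regions of $\Omega\cap Q^*$. For $x\in X_m\cap Q$ and $z\in Z_j(x)$ we have $z\in Q^*$ and
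\[
K_{a(x)}(x)\subset K'(x)\subset cK_{a(x)}(x),\qquad K(z)\cap B_{2\sigma}\subset K'(z),
\]
with $c=c(d)$. In particular, $K'(x)\subset c\lambda RK'(z)$. Therefore
\[
T_jf(x)\lesssim T^{c\lambda R}_{\Omega\cap Q^*}(f\mathbf 1_{Q^*})(x).
\]
The cubes $Q^*$ have bounded overlap, so (\ref{onescale}) follows from Proposition \ref{Hardy}.

Now let $x\in X_m$ and $z\in Z_j(x)\cap X_{m-k}$. By (\ref{mac}) we have $a(z)\leq(1+\lambda)a(x)$, so $k\geq-k_0$ with $k_0=k_0(d)$. Also $a(z)<\varepsilon a(x)$ for $\varepsilon=2^{1-k}$. The set $K_{a(x)}(x)$ contains a centered $(d-j+1)$-dimensional ball of radius $a(x)$, and hence $\varepsilon K_{a(x)}(x)\not\subset K(z)$. This means that $z+\varepsilon K_{a(x)}(x)\not\subset\Omega$. After a linear change of variables that places $K_{a(x)}(x)$ between $B_1$ and $B_{\sqrt d}$, estimate (\ref{layer}) gives
\[
T_j\mathbf 1_{X_{m-k}}(x)\lesssim2^{-k},\qquad x\in X_m.
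\]
By H\"older's inequality with exponent $p/p_0$ and by (\ref{onescale}),
\begin{align*}
\int_{X_m}T_j(f\mathbf 1_{X_{m-k}})^p
&\lesssim2^{-k(p-p_0)}\int_{X_m}T_j(f^{p/p_0}\mathbf 1_{X_{m-k}})^{p_0}\\
&\lesssim2^{-k(p-p_0)}R^{\beta p_0}\int_{X_{m-k}}f^p.
\end{align*}
We sum over $m$, take $p$-th roots, and then sum over $k\geq-k_0$.
\end{proof}

\subsection{} For $S=\Omega\cap B$ let $S^R=\{z\in S:S-z\subset RK(z)\}$. For $y\in\Omega$ define
\[
N^R_\Omega f(y)=\sup_{S\ni y}\frac1{|S|}\int_{S^R}f,\qquad N_\Omega f(y)=\sup_{S\ni y}\frac1{|S|}\int_Sf.
\]
These definitions also make sense for unbounded $\Omega$.

\begin{proposition}\label{balls}
Let $\Omega$ be any open convex set. If $(p,\beta)$ is admissible, then $\|N_\Omega^Rf\|_p\lesssim R^\beta\|f\|_p$. In particular, $\|N_\Omega f\|_p\lesssim\|f\|_p$ for $p>2-2/d$.
\end{proposition}

\begin{proof}
The second assertion follows from the first by taking $\beta=0$ and letting $R\to\infty$. We may assume that $\Omega$ is bounded, because for $B\subset B_n$ the sets $S$ and $S^R$ do not change when $\Omega$ is replaced by $\Omega\cap B_{3n}$.

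\emph{Step 1: the shape of $S$.} Let $S=\Omega\cap B(c,r)$ have diameter $\rho$, and choose $x+E_0\subset S\subset x+dE_0$ by John's theorem. We claim that
\begin{equation}\label{shape}
S-x\subset dK_\rho(x),\qquad K_\rho(x)\subset6(S-S).
\end{equation}
The first inclusion holds because $E_0\subset K_\rho(x)$. For the second, take $y\in S$ with $|y-x|\geq\rho/3$, and let $m=(x+y)/2$. The parallelogram law gives $|m-c|^2<r^2-\rho^2/36$. If $u\in K_\rho(x)$ and $u\cdot(m-c)\leq0$, then $m+u/6\in B(c,r)$. The point $m+u/6$ also lies in $\Omega$, being the midpoint of $y$ and $x+u/3$. Thus $u/6\in S-S$, and (\ref{shape}) follows by symmetry.

Since $S-S\subset2dE_0$, we obtain
\begin{equation}\label{shape2}
|K_\rho(x)|\lesssim|S|,\qquad K_\rho(x)\subset12RK(z)\quad\text{for }z\in S^R.
\end{equation}

\emph{Step 2: domination by an interior average.} Put
\[
\Phi=f+\sum_{j=1}^dT_jf,\qquad U=\tfrac14K(x)\cap B_{2d^2\rho}.
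\]
Then $|U|\lesssim|S|$ and $S\subset x+4dU$. We show that
\begin{equation}\label{dom}
\int_{S^R}f\lesssim\int_{x+U}\Phi.
\end{equation}
Let $E\subset K(x)\subset\sqrt dE$, where $E$ has semi-axes $s_1\leq\dots\leq s_d$. Let $j$ be the number of semi-axes not exceeding $8d\rho$, and let $F$ be the span of the corresponding axes. For $z\in S^R$ write $z-x=u+w$ with $u\in F^\perp$ and $w\in F$. By (\ref{shape}) we have $|u|<d\rho$, and therefore $u\in E/8\subset K(x)/8$. If $j=0$, then $z\in x+U$, and (\ref{dom}) is immediate.

Suppose that $j\geq1$, and put $a=a_j(x)$. By (\ref{axes}) we have $s_j\leq a\leq8d^{3/2}\rho$. Since $w\in F\cap d^{3/2}E$, we get $w\in d^{3/2}K_a(x)$. Consider any point
\[
y\in x+u+\tfrac18K_a(x).
\]
Then $y\in x+U$. By (\ref{mac}) we have $\frac34K(x)\subset K(y)\subset\frac54K(x)$, whence
\[
\tfrac34K_a(x)\subset K_{a_j(y)}(y)\subset\tfrac54K_a(x).
\]
It follows that
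\[
z-y\in\big(d^{3/2}+\tfrac18\big)K_a(x)\subset\lambda K_{a_j(y)}(y),
\]
and, by (\ref{shape2}), that
\[
K_{a_j(y)}(y)\subset10d^{3/2}K_\rho(x)\subset\lambda RK(z).
\]
Thus $z\in Z_j(y)$ for all $y$ in a subset of $x+U$ of measure $8^{-d}|K_a(x)|$. For these $y$ we also have $|K_{a_j(y)}(y)|\lesssim|K_a(x)|$. Fubini's theorem now gives $\int_{S^R}f\lesssim\int_{x+U}T_jf$, which proves (\ref{dom}).

\emph{Step 3: covering.} Let $t>0$, and consider finitely many sets $S_i$ with $\int_{S_i^R}f>t|S_i|$. Attach $x_i,\rho_i,U_i$ to $S_i$ as above. By (\ref{dom}), the average of $\Phi$ over $x_i+U_i$ is $\gtrsim t$.

Suppose that $x_i+U_i$ meets $x_l+U_l$ and that $\rho_l\leq\rho_i$. Applying (\ref{mac}) at a common point gives $K(x_l)\subset\frac53K(x_i)$. Hence $U_l\subset2U_i$ and
\[
S_l\subset x_i+(8d+3)U_i.
\]
We select a disjoint subfamily of the sets $x_i+U_i$ greedily, in order of decreasing $\rho_i$. Then H\"older's inequality and Proposition \ref{scales} give
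\[
\Big|\bigcup_iS_i\Big|\lesssim\sum_{i\text{ selected}}|U_i|\lesssim t^{-p}\|\Phi\|_p^p\lesssim t^{-p}R^{\beta p}\|f\|_p^p.
\]
The set $\{N_\Omega^Rf>t\}$ is a countable union of such sets $S_i$. So $N_\Omega^R$ is of weak type $(p,p)$, with constant $\lesssim R^\beta$, for every admissible pair. To obtain the strong type, interpolate between a smaller admissible exponent and the trivial bound on $L^\infty$.
\end{proof}

\section{Measures modeled on the cone}

In this section $d\geq3$, and constants may depend on $d$ and $\gamma$. For $\gamma>0$ let
\[
V_\gamma(x)=|x'|-\gamma\log(\gamma+|x'|)+x_d,
\]
and let $V_0(x)=|x'|+x_d$. These functions are convex, since $r-\gamma\log(\gamma+r)$ is convex and increasing for $r\geq0$. Put $d\mu_\gamma=e^{-V_\gamma}dx$.

\subsection{} The obstruction comes from half-spaces that are almost tangent to the cone $\{x_d=-|x'|\}$.

\begin{proposition}\label{lower}
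Let $\gamma\geq0$ and $p=p_d(\gamma)$. Then the operator $M$ associated with $\mu_\gamma$ is not of weak type $(p,p)$.
\end{proposition}

\begin{proof}
Let $\kappa=\gamma+d/2$, so that $\kappa p=\gamma+d-1$. For large $R$ and $\omega\in\mathbb S^{d-2}$ consider the half-space
\[
H_\omega=\{x:x_d+(1-1/R)\,x'\cdot\omega>0\}.
\]
Integrating first in $x_d$ and then in polar coordinates $x'=r\theta$, we obtain
\begin{align*}
\mu_\gamma(H_\omega)&\lesssim\int_0^\infty(1+r)^\gamma e^{-r/R}r^{d-2}\int_{\mathbb S^{d-2}}e^{-r(1-\theta\cdot\omega)/2}\,d\theta\,dr\\
&\lesssim\int_0^\infty(1+r)^\gamma e^{-r/R}r^{(d-2)/2}\,dr\lesssim R^\kappa.
\end{align*}
Let
\[
\Lambda=\{x:1\leq|x'|\leq R/4,\ 1/2<x_d+|x'|<1\},\qquad f(x)=|x'|^{-\kappa}\mathbf 1_\Lambda(x).
\]
On $\Lambda$ the density of $\mu_\gamma$ is comparable to $|x'|^\gamma$. Hence
\[
\mu_\gamma(\Lambda)\approx R^{\kappa p},\qquad\|f\|_{L^p(\mu_\gamma)}^p\approx\log R.
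\]

A point $x\in\Lambda$ with $x'=r\theta$ belongs to $H_\omega$ whenever $r(1-\theta\cdot\omega)\leq1/4$. For $r\geq1$ the set of such $\theta$ has measure $\gtrsim r^{-(d-2)/2}$. Therefore the half-spaces $H_\omega$ cover $\Lambda$, and
\[
\int_{H_\omega}f\,d\mu_\gamma\gtrsim\int_1^{R/4}r^{-\kappa+\gamma+(d-2)/2}\,dr\approx\log R.
\]
Each $H_\omega$ is an increasing union of balls, so $Mf\gtrsim R^{-\kappa}\log R$ on $\Lambda$. Weak type $(p,p)$ would give $(\log R)^p\lesssim\log R$, which is impossible because $p>1$.
\end{proof}

\subsection{} The matching positive result will follow from Theorem \ref{T2} and the next statement.

\begin{proposition}\label{cond}
If $0<\gamma'<\gamma$, then $V_\gamma$ satisfies $(C_{\gamma'})$.
\end{proposition}

\begin{proof}
Let the oscillation of $V_\gamma$ on $[y,z]$ be at most $k$, and put $L=|y'-z'|$. If $L=0$, then $V_\gamma$ is affine on the line through $y$ and $z$, and (\ref{Cg}) holds with $R=k$.

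Otherwise let $x(s)=z+s(y-z)/L$ and $\varphi(s)=V_\gamma(x(s))$. Put $r(s)=|x'(s)|$, $b=\min_{s\in\R}r(s)$ and $w(s)=\gamma+r(s)$. The function $\varphi$ is $C^2$, and direct differentiation gives
\[
\varphi''(s)=\frac{\gamma+b^2/r(s)}{w(s)^2},
\]
where $b^2/r(s)$ is read as $0$ if $b=0$.

Let $w_0=w(0)$. We have $\varphi''(s)\approx\varphi''(0)$ for $|s|\leq w_0/4$. Indeed, $r$ is $1$-Lipschitz, so $w(s)\approx w_0$ there. If $r(0)\geq\gamma$, then also $r(s)\approx r(0)$. If $r(0)<\gamma$, then $b^2/r(s)\leq r(s)\leq2\gamma$.

Put $\ell=\min(L,w_0/4)$. From $\varphi(0)+\varphi(\ell)-2\varphi(\ell/2)\leq2k$ we get $\varphi''(0)\ell^2\lesssim k$, and then Taylor's formula gives $|\varphi'(0)|\ell\lesssim k$. Hence $\varphi(-c\ell/k)\leq\varphi(0)+1$ for a small constant $c>0$. Thus (\ref{Cg}) holds with some
\[
R\lesssim k(1+L/w_0).
\]

It remains to bound $L/w_0$. Fix $\varepsilon\in(0,1)$ with $\gamma'<(1-\varepsilon)\gamma$, and let $m=\varepsilon L$. By convexity, $\varphi'(m)\leq k/(L-m)$. Since $\varphi''(s)\geq\gamma/(w_0+s)^2$ for $s\geq0$,
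\[
\gamma\big(\log(1+m/w_0)-1\big)\leq\int_0^ms\varphi''(s)\,ds=\varphi(0)-\varphi(m)+m\varphi'(m)\leq\frac{k}{1-\varepsilon}.
\]
Therefore $k(1+L/w_0)\leq Ae^{k/\gamma'}$, with $A$ independent of $k$, $y$ and $z$.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

We reduce the problem to Proposition \ref{balls} by decomposing $\mu$ along the level sets of $V$. Let $O$ be the interior of $\{V<\infty\}$, which carries the whole measure $\mu$. For $b\in\mathbb Z$ put
\[
\Omega_b=\{x\in O:V(x)<b\},\qquad L_b=\Omega_{b+1}\setminus\Omega_b.
\]
The sets $\Omega_b$ are open and convex. We assume that $f\geq0$ and write $p'=p/(p-1)$.

\begin{proof}[Proof of Theorem \ref{T1}\,{\rm(a)}]
The case $p=\infty$ is trivial, so let $p<\infty$. Let $\mu(B)>0$, and let $b$ be the integer part of $\inf_{B\cap O}V$. This infimum is finite because a convex function is bounded below on bounded sets. Choose $x_0\in B\cap\Omega_{b+1}$. For $n\geq2$ the homothety with center $x_0$ and ratio $1/n$ maps $B\cap\Omega_{b+n}$ into $B\cap\Omega_{b+2}$. Hence
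\[
|B\cap\Omega_{b+n}|\leq n^d|B\cap\Omega_{b+2}|\leq n^de^{b+2}\mu(B).
\]
Let $x\in B\cap L_{b+l}$, where necessarily $l\geq0$. For $k\geq0$ put $n=k+l+2$. Then
\begin{equation}\label{red}
\frac1{\mu(B)}\int_{B\cap L_{b+k}}f\,d\mu\leq\frac{e^{2-k}n^d}{|B\cap\Omega_{b+n}|}\int_{B\cap L_{b+k}}f\,dx\leq e^{2-k}n^dN_{\Omega_{b+n}}(f\mathbf 1_{L_{b+k}})(x).
\end{equation}
Consequently, on $O$,
\[
Mf\leq\sum_{k,l\geq0}e^{2-k}n^dF_{k,l},\qquad F_{k,l}=\sum_{b\in\mathbb Z}\mathbf 1_{L_{b+l}}N_{\Omega_{b+n}}(f\mathbf 1_{L_{b+k}}).
\]
The terms of $F_{k,l}$ have disjoint supports, so Proposition \ref{balls} gives
\[
\|F_{k,l}\|_{L^p(\mu)}^p\lesssim\sum_{b\in\mathbb Z}e^{-b-l}\int_{L_{b+k}}f^p\,dx\lesssim e^{k-l}\|f\|_{L^p(\mu)}^p.
\]
Therefore
\[
\|Mf\|_{L^p(\mu)}\lesssim\sum_{k,l\geq0}n^de^{-k/p'-l/p}\|f\|_{L^p(\mu)}\lesssim\|f\|_{L^p(\mu)},
\]
with constants depending only on $d$ and $p$.
\end{proof}

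\begin{proof}[Proof of Theorem \ref{T2}]
Since $p_d(\gamma)<2$, we may assume by interpolation that $p\leq2$. The inequality $p>p_d(\gamma)$ is equivalent to $(d-1)/p-d/2<\gamma/p'$. So there is an admissible pair $(p,\beta)$ with $\beta<\gamma/p'$.

In the notation of the previous proof, let $S=B\cap\Omega_{b+n}$ and $R=Ae^{n/\gamma}$. The oscillation of $V$ on $S$ is at most $n$. Take $z\in B\cap L_{b+k}$ and $y\in S$. By $(C_\gamma)$,
\[
V\big(z-(y-z)/R\big)<b+k+2\leq b+n.
\]
Also $z+(y-z)/R\in\Omega_{b+n}$ by convexity. Thus $z\in S^R$, where the Macbeath regions are those of $\Omega_{b+n}$. We may therefore replace $N_{\Omega_{b+n}}$ by $N^R_{\Omega_{b+n}}$ in (\ref{red}). Proposition \ref{balls} now yields
\[
\|Mf\|_{L^p(\mu)}\lesssim A^\beta\sum_{k,l\geq0}n^de^{\beta n/\gamma-k/p'-l/p}\|f\|_{L^p(\mu)}.
\]
The series converges because $\beta/\gamma<1/p'\leq1/p$.

Finally, let $V$ be a convex polynomial. If the oscillation of $\varphi(t)=V(z+t(y-z))$ on $[0,1]$ is at most $k$, then $|\varphi'|\leq ck$ on $[-1,1]$, with $c\geq1$ depending only on the degree of $V$. Hence (\ref{Cg}) holds with $R=ck$. So $V$ satisfies $(C_\gamma)$ for every $\gamma>0$, and $p_d(\gamma)\to1$ as $\gamma\to\infty$.
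\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}\,{\rm(b)}]
Choose $\gamma\geq0$ with $p_d(\gamma)=p_0$, and consider $\mu_\gamma$. By Proposition \ref{lower} and interpolation, $P_w\subset(p_0,\infty]$. The inclusion $(p_0,\infty]\subset P_s$ follows from part (a) if $\gamma=0$. If $\gamma>0$, it follows from Proposition \ref{cond} and Theorem \ref{T2} on letting $\gamma'\to\gamma$.

It remains to consider $d\mu=e^{-|x'|-|x_d|}dx$ and $p_0=2-2/d$. This measure coincides with $\mu_0$ on $\{x_d>0\}$, and translation by $(0,n)$ multiplies $\mu_0$ by $e^{-n}$. A weak type $(p_0,p_0)$ inequality for $\mu$ would therefore hold, with the same constant, for $\mu_0$ and the balls contained in $B_n$. Letting $n\to\infty$ contradicts Proposition \ref{lower}. Together with part (a), this gives $P_s=P_w=(p_0,\infty]$.
\end{proof}

\end{document}
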